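# Curved analogues of invariant differential operators in conformal, Grassmannian and CR geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which invariant differential operators between irreducible bundles on the conformal sphere extend to all conformal manifolds. This confirms a conjecture of Gover and Hirachi. We solve the same problem for almost Grassmannian structures of every type, and for almost quaternionic structures, with arbitrary torsion. In contrast, we prove that every CR invariant power of the sub-Laplacian extends to all integrable CR manifolds.

## 1. Results

A *flat operator* is an invariant linear differential operator on the homogeneous model of a geometry. A *curved analogue* is a natural invariant operator, defined on all geometries of that type, which agrees with the flat operator on the model.

### 1.1 Conformal geometry

Let $n\ge4$ be even. Each irreducible finite-dimensional representation $V$ of $\mathfrak{so}(n+2,\mathbb C)$ has a Bernstein–Gelfand–Gelfand (BGG) resolution $0\to V\to E_0\to\dots\to E_n\to0$. There is also a *longest* flat operator $L_V:E_0\to E_n$.

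Eastwood and Slovák [ES] proved that every flat operator between irreducible bundles has a curved analogue, except possibly the $L_V$. For trivial $V$, the critical operator of [GJMS] is a curved analogue. Graham [Gr] proved nonexistence for $\Delta^3$ in dimension four. Gover and Hirachi [GH] proved it for all $\Delta^k$ with $k>n/2$, that is, for the remaining $L_V$ acting on densities. In their introduction they suggest that the same holds for every nontrivial $V$.

**Theorem A.** *In every even dimension $n\ge4$ and every signature, $L_V$ has no curved analogue if $V$ is nontrivial. Hence, in dimensions $\geq 3$, these are exactly the flat conformal operators between irreducible bundles that have no curved analogue.*

For example, in even dimension $n$ there is no conformally invariant odd power of the Dirac operator of order greater than $n$.

### 1.2 Almost Grassmannian geometry

Consider structures of type $(p,q)$, with $2\le p\le q$ and $N=p+q$, in any real form. These include the almost quaternionic structures, for which $p=2$.

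The BGG operators have curved analogues [CSS]. For $p=2$ there are also nonstandard fourth-order flat operators $\square_k$, $0\le k\le q-2$, between the $\mathfrak{sl}_2$-trivial components of $\Omega^{2k}$ and $\Omega^{2k+4}$. Gover and Slovák [GS] extended them to torsion-free structures. Návrat [N] extended $\square_0$ to arbitrary torsion. Slovák and Souček [SS] classified the strongly invariant operators for type $(3,3)$.

Let $\mathbb E$ be the fibre of an irreducible bundle. Its *label* is the highest weight of $\mathbb E^*$ plus $(N-1,\dots,0)$:
$$\lambda=(a_1>\dots>a_p\mid b_1>\dots>b_q),$$
taken modulo a common shift. Non-scalar flat operators occur only for integral labels.

List the integers in decreasing order. Mark an integer with the *letter* $\mathsf a$ if it occurs only among the $a_i$, and with the letter $\mathsf b$ if only among the $b_j$. Mark it $\times$ if it occurs among both and $\circ$ if among neither. Read $\mathsf b$ as an opening bracket and $\mathsf a$ as a closing bracket, and join matching letters by *arcs*.

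The simple module with label $\mu$ occurs in the generalized Verma module $M(\lambda)$ exactly when $\lambda$ is obtained from $\mu$ by *reversing* some arcs of $\mu$, that is, by swapping their end letters. The multiplicity is then one (see [BS]). So a nonzero flat operator $E_\lambda\to E_\mu$ is unique up to scale and determines a set of reversed arcs. Call it *nested* if some reversed arc encloses another arc.

Call the following nested operators *exceptional*:

* for $p=2$, all the $\square_k$;
* for $p\ge3$, the fourth-order operator $\square_0:\Omega^0\to\Omega^4$ and its formal adjoint.

**Theorem B.** *A non-scalar flat operator between irreducible bundles has a curved analogue on all almost Grassmannian structures of type $(p,q)$ if and only if it is unnested or exceptional.*

In particular, for $p=2$, a nonstandard operator in the BGG pattern of $V$ has a curved analogue exactly when $V$ is trivial.

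### 1.3 CR geometry

In dimension $2n+1$ there is a flat operator
$$P_{w,w'}:\mathcal E(w,w')\to\mathcal E(w-k,w'-k)$$
with principal part $\Delta_b^k$ whenever $k=n+1+w+w'$ is a positive integer. Gover and Graham [GG] constructed curved analogues when $(w,w')\notin\mathbb N_0^2$, when $w=w'=0$, and when $n=1$. Gover and Hirachi [GH] asked whether this is sharp. The further case $w=w'=1$ was obtained in [HMM].

**Theorem C.** *For every $n\ge1$, every $P_{w,w'}$ has a curved analogue on integrable Levi-nondegenerate CR manifolds.*

### 1.4 Method

As in [GH], we linearize at the flat structure. The new observation is that a curved analogue yields a first-order coupling to line bundle connections, unless the infinitesimal character is trivial. This coupling is easy to obstruct. We also use Jantzen–Zuckerman translation, whose curved form goes back to Eastwood and Rice (see [ES]).

## 2. The obstruction

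In §§2–5, $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ is the conformal or Grassmannian graded Lie algebra, and $\mathfrak p=\mathfrak g_0\oplus\mathfrak g_1$. We work locally, with complex bundles. We take $G_0$ connected; further components can be restored by averaging.

A structure is given by a $\mathfrak g_{-1}$-valued coframe $\theta$, modulo $G_0$-valued gauge transformations. Sections of an irreducible bundle $E$ are then $\mathbb E$-valued functions. A *natural operator* is a rule $\theta\mapsto L_\theta$, equivariant under diffeomorphisms and gauge transformations, whose coefficients depend smoothly on a finite jet of $\theta$. This includes all invariant operators given by universal curvature formulas. The operators we construct are polynomial in the derivatives of $\theta$.

The flat structure is $\theta_0=dx$ on $\mathfrak g_{-1}$. Flat operators are the $\mathfrak g$-equivariant ones, and we also allow them between reducible homogeneous bundles. A flat operator $E\to F$ is dual to a homomorphism $M(F)\to M(E)$, where $M(E)=U(\mathfrak g)\otimes_{U(\mathfrak p)}\mathbb E^*$.

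**Definition.** A flat operator $L:E\to F$ is *gaugeable* if there is a $\mathfrak g$-equivariant bidifferential operator $B:\Omega^1\otimes\Gamma(E)\to\Gamma(F)$ such that, for all functions $\phi$,
$$B(d\phi,u)=[L,\phi]u=L(\phi u)-\phi Lu .$$

**Lemma 1.** *Flat operators of order at most one are gaugeable. Gaugeability is preserved by linear combinations, compositions and formal adjoints. It is also preserved by tensoring with, or taking the partial trace over, a finite-dimensional $\mathfrak g$-module.*

*Proof.* In order at most one, take $B$ to be the first-order symbol. For compositions and adjoints, use $[L_1L_2,\phi]=[L_1,\phi]L_2+L_1[L_2,\phi]$ and $[L^*,\phi]=-[L,\phi]^*$. In the other cases, apply the same operation to $B$. ∎

Let $X_i,X^i$ be dual bases of $\mathfrak g$. For a finite-dimensional module $V$, the operator $C_V=\sum X_i\otimes X^i$ on $\Gamma(E)\otimes V$ is a flat operator of order at most one.

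**Proposition 2.** *Let $L:E\to F$ be a flat operator between irreducible bundles that has a curved analogue.*

1. *$(L\otimes1)C_V$ is gaugeable for every $V$.*
2. *If the infinitesimal character of $\Gamma(E)$ is not that of the trivial module, then $L$ is gaugeable.*

*Proof.* Put $\dot L(h)=\frac{d}{dt}\big|_{0}L_{\theta_0+th}$. Then $\dot L(h)u$ is bidifferential in $h$ and $u$.

Let $\kappa=(\xi,A)$ consist of a vector field and a $\mathfrak g_0$-valued function. It acts on coframes and on sections by $\mathcal L_\xi+A$. Differentiating the naturality condition gives
$$\dot L(\kappa\cdot\theta_0)=[\kappa,L],\tag{1}$$
$$\dot L(\kappa\cdot h)=[\kappa,\dot L(h)]\qquad\text{if }\kappa\cdot\theta_0=0.\tag{2}$$

The elements of $\mathfrak g$ are the pairs $X=(\xi_X,A_X)$ with $X\cdot\theta_0=0$. For a function $\phi$, the pair $(\phi\xi_X,\phi A_X)$ acts on sections by $u\mapsto\phi\,Xu$. It sends $\theta_0$ to $d\phi\otimes\theta_0(\xi_X)$. Since $X$ commutes with $L$, equation (1) gives
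$$\dot L\big(d\phi\otimes\theta_0(\xi_X)\big)=-[L,\phi]X.\tag{3}$$

Define
$$B(\alpha,u\otimes v)=-\sum_i\dot L\big(\alpha\otimes\theta_0(\xi_{X_i})\big)u\otimes X^iv .$$
By (2), $B$ is equivariant. By (3), $B(d\phi,\cdot)=[L\otimes1,\phi]C_V$. The remaining term $(L\otimes1)[C_V,\phi]$ of $[(L\otimes 1)C_V,\phi]$ is supplied by the symbol of $C_V$. This proves part 1.

The central elements $z=\operatorname{tr}_V(C_V^k)$, $k\ge1$, annihilate the trivial module. Together with $1$ they span the centre of $U(\mathfrak g)$, because their symbols $\operatorname{tr}_V X^k$ span the invariant polynomials of positive degree (Chevalley). Under the hypothesis of part 2, some such $z$ therefore acts on $\Gamma(E)$ by a nonzero scalar. Now
$$Lz=\operatorname{tr}_V\big((L\otimes1)C_V\circ C_V^{k-1}\big)$$
is gaugeable by part 1 and Lemma 1. ∎

## 3. Proof of Theorem A

We use two standard facts about the flat model. Regard $V$ as the kernel of the first BGG operator $D_0:E_0\to E_1$. Define $m:\Omega^0\otimes V\to\Gamma(E_0)$ by $m(\phi\otimes v)=\phi v$.

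* There are flat splitting operators $S_j:E_j\to\Omega^j\otimes V$ with $mS_0=1$ and $dS_0=S_1D_0$ [CSS].
* For even $n\ge4$, there is no nonzero flat operator $E_1\to E_n$ [BC, ES].

**Proposition 3.** *No $L_V$ is gaugeable, even for trivial $V$.*

*Proof.* First, $L_V$ annihilates $V$. Otherwise $V$ would embed in $\Gamma(E_n)$, and evaluation at the origin would make $\mathbb E_n$ a $\mathfrak p$-quotient of $V$. But the only irreducible such quotient is $\mathbb E_0$.

Suppose $B$ gauges $L_V$. Let $A:\Omega^1\otimes V\to\Gamma(E_n)$ be its restriction, which is a flat operator. For $v\in V$ we have $A(d\phi\otimes v)=L_V(\phi v)$, so $Ad=L_Vm$. Therefore
$$L_V=L_VmS_0=AdS_0=(AS_1)D_0 .$$
The flat operator $AS_1:E_1\to E_n$ vanishes. Hence $L_V=0$, a contradiction. ∎

The module $\Gamma(E_0)$ has the infinitesimal character of $V$. So Propositions 2 and 3 give the nonexistence statement of Theorem A. The existence statements are those of [ES, GJMS]. ∎

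## 4. Grassmannian operators: reduction to the exceptional cases

**Lemma 4.** *Let $L:E_\lambda\to E_\mu$ be a nonzero flat operator. Each of the following moves, applied to both labels, produces a nonzero flat operator $L':E_{\lambda'}\to E_{\mu'}$. If $L$ is gaugeable, so is $L'$.*

1. *Slide: exchange a letter with a neighbouring $\circ$ or $\times$.*
2. *Contract: if $\mu$ has $\mathsf{ba}$ at consecutive integers, replace these two marks by $\times\circ$.*
3. *Delete: remove one of $a_1,a_p,b_1,b_q$, provided it is the same for $\lambda$ and $\mu$ and its block has at least two entries. This lowers $p$ or $q$.*

*For slides and contractions, $L'=\pi(L\otimes1_V)\iota$. Here $V$ is $\mathbb C^N$ or its dual, and $\iota,\pi$ are flat operators of order at most one.*

*Proof.* Tensoring a generalized Verma module with $\mathbb C^N$ gives a module with a Verma filtration. Its factors arise by raising one entry of the label by one, keeping both blocks strictly decreasing. Tensoring with the dual lowers an entry.

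For a slide or contraction, let $\mathcal T$ be the exact functor given by the appropriate tensor product followed by projection to the new infinitesimal character. Exactly one factor survives, so $\mathcal TM(\lambda)=M(\lambda')$ and $\mathcal TM(\mu)=M(\mu')$. This defines $L'$.

Let $\mathcal T^*$ be the adjoint functor. The Verma factors of $\mathcal T^*M(\mu')$ are $M(\mu)$ and, for a contraction, one factor of higher weight. Thus $M(\mu)$ is a quotient of $\mathcal T^*M(\mu')$. If $I$ is the image of $M(\mu)$ in $M(\lambda)$, then
$$\operatorname{Hom}(M(\mu'),\mathcal TI)=\operatorname{Hom}(\mathcal T^*M(\mu'),I)\ne0 .$$
Hence $L'\neq0$.

The grading element has two consecutive eigenvalues on $\mathbb E_\lambda\otimes V$, one of which is its eigenvalue on $\mathbb E_{\lambda'}$. The same holds for $\mu$. By homogeneity, $\iota$ and $\pi$ have order at most one. Lemma 1 now gives the gaugeability claim.

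For deletion, represent $L$ by a highest weight vector $v\in M(\lambda)$. Let
$$m^*:M(\lambda)\to M(\Omega^0)\otimes M(\lambda),\qquad d^*:M(\Omega^1)\to M(\Omega^0)$$
be dual to multiplication and to $d$. Then $L$ is gaugeable exactly when there is a highest weight vector $\tilde v\in M(\Omega^1)\otimes M(\lambda)$, of the same weight as $v$, with
$$(d^*\otimes1)\tilde v=m^*v-1\otimes v.\tag{4}$$

In each of these three Verma modules, take the lowest eigenspace of the matrix unit $e_{NN}\in\mathfrak{gl}_N$. It is the corresponding Verma module for type $(p,q-1)$. If $b_q$ is the same for $\lambda$ and $\mu$, then $v$ and $\tilde v$ lie in the lowest eigenspaces. So $v$ and equation (4) restrict to type $(p,q-1)$.

The case of $a_1$ is symmetric. Taking formal adjoints replaces a label by $(-a_p,\dots,-a_1\mid-b_q,\dots,-b_1)$, which gives the cases of $a_p$ and $b_1$. ∎

**Proposition 5.** *A nested operator is not gaugeable. An unnested operator is a composition of flat operators of order at most one; it is gaugeable and has a curved analogue.*

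*Proof.* Let $L$ be nested. Choose a reversed arc $\gamma$ that encloses another arc and is enclosed by no reversed arc. Choose an arc $\gamma'$ immediately inside $\gamma$.

Keep $\gamma$, $\gamma'$ and the arcs enclosing $\gamma$. Remove all other arcs by slides and contractions, innermost first. Slide the four ends of $\gamma,\gamma'$ to consecutive integers. The two labels now agree outside these four positions, so all other entries can be deleted.

We obtain a nonzero flat operator of type $(2,2)$, which is four-dimensional conformal geometry. Its target is $\mathsf{bbaa}=\Omega^4$. Its source is $\mathsf{aabb}=\Omega^0$ or $\mathsf{abab}=\Omega^1$. The second is impossible by §3, so
$$\gamma'\text{ is also reversed.}\tag{5}$$
The operator $\Omega^0\to\Omega^4$ is not gaugeable by Proposition 3. Hence neither is $L$.

Now let $L$ be unnested, with reversed arcs $\gamma_1,\dots,\gamma_s$. Slides can be undone by slides. By Lemma 4 and uniqueness, we may therefore assume that each $\gamma_j$ joins consecutive integers.

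Reverse these arcs one at a time, obtaining labels $\mu=\mu_0,\dots,\mu_s=\lambda$. The module $\mathbb E_{\mu_{j-1}}$ occurs in $\mathfrak g_1\otimes\mathbb E_{\mu_j}$, and the two labels have the same Casimir eigenvalue. This is the standard criterion for a nonzero first-order flat operator $E_{\mu_j}\to E_{\mu_{j-1}}$.

The composition of these operators is nonzero, by induction on $s$. Indeed, contracting $\gamma_s$ turns the $s$-th operator into a nonzero scalar, and the others into nonzero operators of the same kind. By uniqueness, the composition is a multiple of $L$.

Finally, a flat operator of order at most one is induced by a $\mathfrak p$-homomorphism on first jets. It therefore extends to every Cartan geometry of the given type [CSS]. Composing these extensions gives a curved analogue of $L$. ∎

**Proposition 6.** *A nested operator with a curved analogue is exceptional.*

*Proof.* By Propositions 2 and 5, the infinitesimal character is trivial. So $\lambda$ and $\mu$ are words in $\mathsf a,\mathsf b$ on the positions $N-1,\dots,0$.

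Contract an occurrence of $\mathsf{ba}$ in $\mu$, at positions $t+1,t$. For the trace form, the Casimir eigenvalues on $\Gamma(E_{\lambda'})$, $\Gamma(E_\lambda)$ and $V$ are $2t+1$, $0$ and $2N-1$. Thus
$$C_V\iota=(t+1-N)\iota,\qquad t+1-N\neq0 .$$
By Proposition 2(1), $L'$ is gaugeable. So *every contraction of $L$ is unnested*.

Some reversed arc encloses an innermost arc. If there were a second innermost arc, contracting it would leave a nested operator. Hence $\mu$ contains $\mathsf{ba}$ exactly once, and its arcs form a single chain.

Since the contraction is unnested, only the two innermost arcs can be reversed. Both are, by (5). Therefore
$$\mu=\mathsf a^i\,\mathsf b^j\,\mathsf a^k\,\mathsf b^l,\qquad
\lambda=\mathsf a^i\,\mathsf b^{j-2}\,\mathsf{aabb}\,\mathsf a^{k-2}\,\mathsf b^l .$$

The adjoint $L^*$ also has a curved analogue. It is nested, because it is not gaugeable. Its target is $\lambda$ read backwards, so $\lambda$ contains $\mathsf{ab}$ exactly once. This means that $i=0$ or $j=2$, and also that $k=2$ or $l=0$. There are four cases.

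* If $j=k=2$, then $L=\square_0$.
* If $i=l=0$, then $L=\square_0^*$.
* If $i=0$ and $k=2$, then $p=2$ and $L=\square_{j-2}$.
* If $j=2$ and $l=0$, then $p=q=2$ and $L=\square_0$. ∎

## 5. Existence of the exceptional operators

For $p=q=2$, the Paneitz operator is the required curved analogue.

In the other cases we use the Casselman–Osborne theorem [CO] in the following form. Let $\mathcal M$ be a quotient of the module of polynomial sections of a bundle in the BGG resolution of $\mathfrak g$. Then every irreducible $\mathfrak g_0$-constituent of $H_1(\mathfrak g_1,\mathcal M)$ has as its label a permutation of
$$(N,\;N-2,\;N-3,\dots,1,\;-1).\tag{6}$$
Here the centre of $\mathfrak{gl}_N$ acts trivially.

The *degree* of a constituent is the eigenvalue of the grading element, so that $\mathfrak g_1$ has degree one. It equals $\sum_{i\le p}(N-i-a_i)$, and also $\sum_{j\le q}(b_j-q+j)$.

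### 5.1 The case $p\ge3$

It suffices to extend $\square_0$, since we can then take adjoints. We construct it in the form $f\mapsto dQ(df)$, modelled on the conformal factorizations of Branson and Gover [BG].

Let $\nabla$ be a Weyl connection, with torsion $T$ and Rho tensor $\mathsf P$. Write $\delta$ for the variation under a change of Weyl connection by a one-form $\Upsilon$.

We have $\mathfrak g_1=\mathbb C^p\otimes\mathbb C^{q*}$. On covariant tensors, let $\tau_{ij}$ exchange the $\mathbb C^p$-indices of slots $i,j$, and let $\pi_{ij}$ exchange the whole slots. The standard transformation rules [CS, §5.1] are
$$\delta T=0,\qquad\delta\mathsf P=\nabla\Upsilon,\qquad
\delta\nabla\alpha=-\tau_{12}(1+\pi_{12})(\Upsilon\otimes\alpha).$$

For a closed one-form $\alpha$, put
$$Q_0=\operatorname{Alt}(\tau_{12}\tau_{23}\nabla\nabla\alpha),\qquad
\beta=\operatorname{Alt}\big(\tau_{12}(\Upsilon\otimes\alpha)\big).$$
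Write $\equiv$ for equality modulo terms algebraic in $\nabla\Upsilon\otimes\alpha$ or in $\Upsilon\otimes T\otimes\alpha$. Let $x_i$ be the 3-tensor with $\Upsilon$ in slot $i$ and the symmetric part of $\nabla\alpha$ in the other two slots. The skew part of $\nabla\alpha$ is a torsion term, so
$$-\delta\nabla\nabla\alpha\equiv\tau_{12}(x_1+x_2)+\tau_{13}(x_1+x_3)+\tau_{23}(x_2+x_3).$$

We have $\tau_{12}\tau_{23}=\tau_{23}\tau_{13}=\tau_{13}\tau_{12}$. Also $\operatorname{Alt}(\tau_{ij}x_k)=0$ for distinct $i,j,k$. Hence
$$\delta Q_0\equiv-\operatorname{Alt}(\tau_{13}x_1+\tau_{23}x_3+\tau_{12}x_2)
=3\operatorname{Alt}(\tau_{23}x_2)\equiv3\operatorname{Alt}\nabla\beta\equiv d\beta .$$
Adding terms in $\mathsf P\otimes\alpha$ removes the terms in $\nabla\Upsilon\otimes\alpha$. We obtain a 3-form $Q_1$ with
$$\delta Q_1=d\beta+R(\Upsilon\otimes T\otimes\alpha),$$
where $R$ is a $G_0$-equivariant linear map.

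Let $K$ be the common kernel of the two maps sending $\Upsilon\otimes T\otimes\alpha$ to $(\delta\nabla T)\otimes\alpha$ and to $T\otimes\delta\nabla\alpha$. We claim that $R$ vanishes on $K$.

The torsion bundle occurs in the BGG resolution of $\mathfrak g$. The kernel of $\Upsilon\otimes T\mapsto\delta\nabla T$ is the degree-two part of $H_1$ of its polynomial sections. A label (6) with $N$ in the second block has degree at least $p\ge3$. So every constituent of this kernel has $a_1=N$, and is therefore not a polynomial representation of $GL_p$.

Consequently, on $K$, contracting the single $\mathbb C^{p*}$-index of $T$ with an index of $T$ or of $\Upsilon$ gives zero. Elements of $K$ are skew in $\Upsilon,\alpha$, so contraction with $\alpha$ gives zero too. By the first fundamental theorem for $GL_p$, every equivariant map to 3-forms factors through these contractions. This proves the claim.

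It follows that $R$ is the variation of a combination of terms in $\nabla T\otimes\alpha$ and $T\otimes\nabla\alpha$. Subtracting these gives $Q$ with $\delta Q=d\beta$. Thus $f\mapsto dQ(df)$ is invariant.

Its symbol at a covector $\xi$ is a nonzero multiple of $\operatorname{tr}\omega\wedge\operatorname{tr}\omega^3$, where $\omega$ is the matrix-valued form $\xi\,dx$. For $\xi$ of rank two this is the pullback of a volume form under a surjection onto $\mathfrak{gl}_2$, so it is nonzero. The modules $S^4\mathfrak g_1$ and $\Lambda^4\mathfrak g_1$ share only the constituent with Young diagram $(2,2)$, which is the target of $\square_0$. Projecting to it and rescaling gives a curved analogue of $\square_0$.

### 5.2 The case $p=2$, $q\ge3$

Write $\square_k:E\to F$. We show that all obstructions to extending it vanish.

**The obstruction spaces.** Consider formal coframes $\theta_0+h$ with $h(0)=0$. Let $\mathfrak k=\prod_{j\ge1}\mathfrak k_j$, where $\mathfrak k_j$ consists of the pairs $(\xi,A)$ that are homogeneous of degrees $j+1$ and $j$. A polynomial natural operator is a polynomial $\mathbb F$-valued function of the jets of $(h,u)$ that is linear in $u$, $G_0$-equivariant and $\mathfrak k$-invariant.

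The map $\kappa\mapsto\kappa\cdot\theta_0$ has kernel $\mathfrak g_1\subset\mathfrak k_1$. Its graded cokernel $W=\bigoplus_{j\ge1}W_j$ is the cokernel, on polynomial sections, of the first BGG operator of $\mathfrak g$. So (6) applies to $H_1(\mathfrak g_1,W)$. The space $W_1$ is the torsion module.

Choose graded $G_0$-invariant complements $\mathfrak k'$ to $\mathfrak g_1$, and $W$ to $\mathfrak k\cdot\theta_0$. Then $\mathfrak k'$ contains $[\mathfrak k,\mathfrak k]$, so it is an ideal. Working degree by degree, a unique element of $\exp\mathfrak k'$ moves $h$ into the complement $W$. This element depends polynomially on $h$.

Let $J$ be the module of polynomial sections of $E$. The $\mathfrak k'$-invariant polynomials linear in $u$ thus form the space $\mathcal N$ of polynomials on $W\times J$ that are linear in $J$. The quotient $\mathfrak g_1=\mathfrak k/\mathfrak k'$ acts on $\mathcal N$. It preserves the filtration $\mathcal N^r$ by order of vanishing at $h=0$, and
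$$\mathcal N^r/\mathcal N^{r+1}\cong(S^rW\otimes J)^*$$
as $\mathfrak p$-modules, with graded duals. The filtration is finite in each degree.

The flat operator is a map $\mathbb F^*\to H^0(\mathfrak g_1,\mathcal N/\mathcal N^1)$. By the long exact cohomology sequences, it lifts to $H^0(\mathfrak g_1,\mathcal N)$ provided that $\mathbb F$ does not occur in $H_1(\mathfrak g_1,W^{\otimes r}\otimes J)$ for any $r\ge1$. Filtering $J$ by degree, it suffices to prove
$$\mathbb F\not\subset H_1(\mathfrak g_1,W^{\otimes r})_d\otimes S^{4-d}\mathfrak g_1\otimes\mathbb E,
\qquad 2\le r+1\le d\le4.\tag{7}$$

**Vanishing.** Say that a module has *spin* $s$ if it is a multiple of $S^s\mathbb C^2$ under $\mathfrak{sl}_2$. Then $\mathbb E$ and $\mathbb F$ have spin $0$, $\mathfrak g_1$ has spin $1$, and $W_1$ has spin $3$.

A label has spin $a_1-a_2-1$ and degree $2q+1-a_1-a_2$. By (6), a constituent of $H_1(\mathfrak g_1,W)_d$ is of one of two kinds:

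* (I) $a_1=q+2$. The spin is $d+2$.
* (II) $b_1=q+2$. The spin is at most $d-2$, and the dual has a weight with third coordinate $3$.

In particular, the action $\mathfrak g_1\otimes W_1\to W_2$ is injective on the spin $2$ part, so its kernel has spin $4$. Also, $H_1(\mathfrak g_1,W)_3$ has no part of spin $3$.

*The case $r=1$.* Kind (I) cannot contribute spin $0$ to (7), since $d+2>4-d$. For kind (II), the dual constituent would have to occur in $\mathbb F^*\otimes S^{4-d}\mathfrak g_1\otimes\mathbb E$. Weights of $\mathbb F^*\subset\Lambda\mathfrak g_{-1}$ have third coordinate at most $2$. Weights of the other two factors have third coordinate at most $0$. So this is impossible.

*The case $r\ge2$, $d=r+1$.* A cycle in $\mathfrak g_1\otimes W_1^{\otimes r}$ is killed by the action on each factor separately. It is therefore symmetric in all its $3r+1$ spinor indices. Its spin $3r+1$ exceeds $4-d$, so it cannot contribute.

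*The case $r=2$, $d=4$.* Write the boundary as $\partial=\partial_1+\partial_2$, according to the factor acted on. Let $x+y$ be a cycle of spin $0$, with
$$x\in\mathfrak g_1\otimes W_1\otimes W_2,\qquad y\in\mathfrak g_1\otimes W_2\otimes W_1 .$$
Then $\partial_1y=0$ and $\partial_2x=0$. The space $H_1(\mathfrak g_1,W)_3\otimes W_1$ has no part of spin $0$. So after subtracting a boundary we may assume $y=0$. For the same reason $x=\partial_2z$, where $z\in\Lambda^2\mathfrak g_1\otimes W_1\otimes W_1$ has spin $0$.

Now $\partial_1x=0$, so the factor $\mathfrak g_1\otimes W_1$ of $x$ has spin $4$. Since the total spin is $0$, the factor $W_2$ also has spin $4$.

By injectivity on spin $2$, the tensor $z$ is symmetric in the four spinor indices belonging to one $\mathfrak g_1$ and the second $W_1$. By skewness the same holds for the other $\mathfrak g_1$. So $z$ is symmetric in five of its eight spinor indices. Since $S^5\mathbb C^2\otimes S^3\mathbb C^2$ has no invariants, $z=0$.

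This proves (7). Together with Propositions 5 and 6 and §5.1, it proves Theorem B. ∎

## 6. Proof of Theorem C

By [GG], we may assume $w,w'\in\mathbb N_0$. We show that the critical operator $P_{0,0}$ is defined on all tractor bundles. We then translate it with tractor $D$-operators, as in [GG].

**The ambient metric.** Let $M\subset\mathbb C^{n+1}$ be a nondegenerate hypersurface. Fefferman's approximate solution $\rho$ of the Monge–Ampère equation gives a function $r=|z^0|^2\rho$ on $\mathbb C^*\times\mathbb C^{n+1}$. It is invariantly determined modulo $O(r^{n+3})$ [F, HMM].

The metric $g_{A\bar B}=\partial_A\partial_{\bar B}r$ is pseudo-Kähler near $r=0$. The field $Z=z^0\partial_0$ satisfies $\nabla_AZ^B=\delta_A^B$. Put $Z_A=\partial_Ar$.

We use smooth tensors all of whose indices, upper or lower, are holomorphic. Such a tensor $u$ has *weight* $(w,w')$ if $\nabla_Zu=wu$ and $\nabla_{\bar Z}u=w'u$. This is a homogeneity condition, independent of the choice of $r$. On these tensors set
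$$\Delta=g^{A\bar B}\nabla_A\nabla_{\bar B}=g^{A\bar B}(\partial_A+\Gamma_A)\partial_{\bar B}.$$

We have $[\Delta,r]=n+2+\nabla_Z+\nabla_{\bar Z}$. Hence, if $rv$ has weight $(w,w')$,
$$\Delta^j(rv)=r\Delta^jv+j(n+1+w+w'-j)\Delta^{j-1}v .$$
It follows that along $r=0$ the operators
$$D_Au=(n+w+w')\nabla_Au-Z_A\Delta u,\qquad
D^Au=(n+w+w')g^{A\bar B}\nabla_{\bar B}u-Z^A\Delta u$$
depend only on $u|_{r=0}$. The same holds for $\Delta^{n+1}u$ when $u$ has weight $(0,0)$.

**Lemma 7.** *These three operators on tensors along $r=0$ are independent of the choice of $r$.*

*Proof.* For another choice $\hat r$ we have $\hat g-g=r^{n+1}\psi$, with $\psi$ a smooth tensor. Therefore
$$\hat\Gamma_A-\Gamma_A=\hat g^{-1}\nabla_A(\hat g-g)=r^nZ_A\Psi+O(r^{n+1})$$
for an endomorphism $\Psi$. Since $g^{A\bar B}Z_A\partial_{\bar B}u=\nabla_{\bar Z}u=w'u$, we obtain
$$(\hat\Delta-\Delta)u=w'r^n\,\Psi\cdot u+O(r^{n+1}).\tag{8}$$
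As $n\ge1$, this proves the claim for $D_A$ and $D^A$.

For $u$ of weight $(0,0)$, write
$$(\hat\Delta^{n+1}-\Delta^{n+1})u=\sum_{j=0}^n\hat\Delta^{n-j}(\hat\Delta-\Delta)\Delta^ju .$$
By the commutator formula, each Laplacian lowers the order of vanishing of a homogeneous tensor by at most one. By (8), the term with $j\ge1$ is therefore $O(r^j)$. For $j=0$ the leading term of (8) vanishes because $w'=0$, so that term is $O(r)$. ∎

**The operators.** Put $P_{0,0}=\Delta^{n+1}|_{r=0}$, acting on tensors of every type. With $k=n+1+w+w'$, define recursively
$$P_{0,w'}=-\frac{D_AP_{0,w'-1}D^A}{w'(k-1)}\quad(w'\ge1),\qquad
P_{w,w'}=-\frac{D^AP_{w-1,w'}D_A}{w(k-1)}\quad(w\ge1).$$
By Lemma 7, these are CR invariant differential operators from weight $(w,w')$ to weight $(w-k,w'-k)$.

They are natural for the same reason as other ambient constructions. Once the Levi form at a point is normalized, their coefficients there are polynomial in a finite jet of the hypersurface. An integrable CR structure embeds formally at each point, uniquely up to formal biholomorphism, so the operators are defined on abstract CR manifolds. In pseudohermitian normal coordinates, their coefficients become universal polynomials in the Tanaka–Webster curvature, torsion and their covariant derivatives.

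**The flat case.** It remains to identify the operators on the model, where $g$ is flat. There $[\Delta,Z_A]=\partial_A$, which gives
$$\Delta^{k-1}D_Au=-Z_A\Delta^ku$$
for $u$ of weight $(w,w')$. For $v$ of weight $(s,s')$ we have, along $r=0$,
$$D^A(Z_Av)=\big((n+s+s'+1)(n+2+s')-s\big)v=(n+1+s')(n+2+s+s')v .$$
At $(s,s')=(w-k,w'-k)$ this constant is $w(k-1)$. Hence
$$D^A\Delta^{k-1}D_A=-w(k-1)\Delta^k .$$
The conjugate computation treats the other recursion. By induction, $P_{w,w'}=\Delta^k|_{r=0}$ on the model. Up to a nonzero constant, this is the flat operator with principal part $\Delta_b^k$ [GG]. This proves Theorem C. ∎
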